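# Bott reciprocity and the cohomology of higher Verlinde categories

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove the conjecture of Benson and Etingof which describes the cohomology ring of the symmetric tensor category $\mathrm{Ver}_{p^{n+1}}$, for all $p$ and $n$. We also compute the extension groups between its simple objects and classify the thick tensor ideals of its stable category. For the analogous categories attached to groups of higher rank, we show that cohomology is finitely generated and find its Krull dimension.

**Key words:** Symmetric tensor categories, Tilting modules, Frobenius kernels, Bott reciprocity, Support varieties.

## Introduction

In characteristic zero, symmetric tensor categories of moderate growth come from supergroups. In characteristic $p$ there are other examples, the basic ones being the higher Verlinde categories
$$\mathrm{Ver}_p\subset \mathrm{Ver}_{p^2}\subset \mathrm{Ver}_{p^3}\subset\cdots$$
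They were constructed by Benson and Etingof for $p=2$, [BE1], and in general by Benson, Etingof and Ostrik, [BEO], and by Coulembier, [C]. Apart from the smallest cases they have no fibre functor, so the usual methods of group cohomology do not apply to them directly.

In [BE2], Benson and Etingof introduced the following graded algebras over the ground field $k$. For odd $p$, let $E_n(p)$ be the span of the monomials of integer degree in
$$k[x_1,\dots,x_n]\otimes\Lambda(\xi_1,\dots,\xi_n),\qquad |x_i|=2-\frac{2}{p^i},\quad |\xi_i|=1-\frac{2}{p^i}.$$
Let $E_n(2)$ be the span of the monomials of integer degree in $k[x_1,\dots,x_n]$, where $|x_i|=1-2^{-i}$. On the basis of computer calculations they conjectured that
$$\operatorname{Ext}^*_{\mathrm{Ver}_{p^{n+1}}}(\mathbf 1,\mathbf 1)\simeq E_n(p).$$
They proved that the left hand side is finitely generated of Krull dimension $n$, and that for $p=2$ it has the expected rank over a system of parameters. We know of no earlier proof of the conjecture.

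Our starting point is an idea of Gruson and Serganova, [GS]. The finite-dimensional modules over a supergroup with reductive even part form a category with enough projectives and, in general, no standard modules. Gruson and Serganova replace the latter by Euler characteristics of line bundles on the flag supervariety. Their main tool is a version of Bott's reciprocity, [Bo]. It expresses multiplicities in the cohomology of a line bundle through the cohomology of the unipotent radical with coefficients in a projective module.

In Section 2 we prove a reciprocity of this kind for $\mathrm{Ver}_{p^{n+1}}$ (Proposition 1). The unipotent radical is borrowed from $SL_2$: we take the cohomology of one of its Frobenius kernels and invert one class. For the trivial line bundle, the reciprocity says that this theory agrees with $\operatorname{Ext}^*(\mathbf 1,-)$ on projective objects. Inverting a class could create cohomology in negative degrees, and Proposition 2 shows that it does not.

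In Section 3 we deduce that the two theories agree everywhere (Theorem 1). This proves the conjecture (Theorem 2) and gives the extension groups between all simple objects (Theorem 3). Section 4 contains the tensor product formula for supports and the classification of thick tensor ideals (Theorem 4). In Section 5 we replace $SL_2$ by a simple group with Coxeter number $h$, for $p\geq 2h-2$. We prove the finite generation conjecture of Etingof and Ostrik, [EO], for the resulting categories (Theorem 5).

Two questions are left open in higher rank: an explicit presentation of the cohomology ring, and the case of smaller primes.

## 1. Notations and context

Let $k$ be algebraically closed of characteristic $p$. Let $G$ be a simple simply connected group of rank $\ell$ with Coxeter number $h$. We assume $p\geq 2h-2$, which is no restriction for $G=SL_2$. Fix a Borel subgroup $B=\mathbb TU$, where $\mathbb T$ is a maximal torus and the roots of $U$ are negative.

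We write $G_j,B_j,U_j$ for the Frobenius kernels, $M^{(j)}$ for the Frobenius twist and $k_\mu$ for a character. The simple, induced and indecomposable tilting modules are $L(\lambda)$, $\nabla(\lambda)$ and $T(\lambda)$. All modules are finite-dimensional. Our reference for algebraic groups is [J].

Fix $n\geq1$ and put $q=p^n$, $St=L((q-1)\rho)$. Let $\mathcal P$ be the category of direct summands of the modules $St\otimes Y$ with $Y$ tilting. By Donkin's formula, [J, II.11 and II.E], its indecomposable objects are
$$T((q-1)\rho+r+qs)\simeq Q_r\otimes T(s)^{(n)},\qquad Q_r=T((q-1)\rho+r),\tag{1}$$
where $r$ is $q$-restricted and $s$ is dominant. Over $G_n$ the module $Q_r$ is the injective hull of $L((q-1)\rho+w_0r)$.

Let $\mathcal N\subset\mathcal P$ consist of the sums of the modules (1) with $s$ outside the open fundamental alcove. For $s$ inside this alcove, $T(s)=L(s)$ and its dimension is prime to $p$. We put $P_0=T(2(q-1)\rho)$.

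The category $\mathcal V=\mathrm{Ver}_{p^{n+1}}(G)$ is a finite symmetric tensor category. It comes with a symmetric monoidal functor $F$ from tilting modules to $\mathcal V$, with the following property.

**(V)** *The functor $F$ is full on $\mathcal P$ and kills $\mathcal N$. It takes the remaining indecomposable objects of $\mathcal P$ to a complete list of indecomposable projective objects of $\mathcal V$.*

For $G=SL_2$ this category is $\mathrm{Ver}_{p^{n+1}}$, see [BEO], [C]. For other groups see [N]; in that case our arguments use nothing about $\mathcal V$ beyond what has just been stated. As in any finite tensor category, projective and injective objects coincide.

Put $A=St\otimes St^*$ and $C=A/k$.

**Lemma 1.** *For $P\in\mathcal P$ the map $P^G\to\operatorname{Hom}(\mathbf 1,FP)$ is surjective. For $P=P_0$ it is an isomorphism of one-dimensional spaces. For any other indecomposable $P\in\mathcal P$ its target is zero.*

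**Proof.** The map $\mathbf 1\to FA$ is a monomorphism and $FP$ is injective. So any map $\mathbf 1\to FP$ extends to $FA$, and the extension comes from a map $A\to P$ by (V). This gives surjectivity.

Let $P\notin\mathcal N$ be indecomposable. Taking first $G_n$-invariants in (1), we see that $P^G=0$ unless $P=P_0$, and that $\dim P_0^G=1$. Since $\mathbf 1$ has an injective hull, $\operatorname{Hom}(\mathbf 1,FP_0)\neq0$. $\square$

Thus $\dim\operatorname{Hom}(\mathbf 1,FP)$ is the number of trivial direct summands in the $G$-module $P^{G_n}$.

Let $\mathcal A$ be the category of $G$-modules $X$ such that $X\otimes St$ is tilting. A short exact sequence in $\mathcal A$ means a short exact sequence of $G$-modules with all three terms in $\mathcal A$. The idea of extending $F$ to this category is taken from [N]; we include the argument.

**Lemma 2.** *(a) The category $\mathcal A$ is closed under tensor products, duals and extensions. Moreover, $\mathcal A\otimes\mathcal P\subset\mathcal P$ and $C\in\mathcal A$.*

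*(b) The functor $F$ extends to an exact symmetric monoidal functor $\mathcal A\to\mathcal V$.*

*(c) For $r$ $q$-restricted and $s$ dominant, $L(r)\otimes T(s)^{(n)}$ lies in $\mathcal A$. The simple objects of $\mathcal V$ are the $FL(r+qs)$ with $s$ in the fundamental alcove.*

**Proof.** (a) If $X\in\mathcal A$, then $X\otimes St$ is a summand of $(X\otimes St\otimes St^*)\otimes St$, hence lies in $\mathcal P$. This gives $\mathcal A\otimes\mathcal P\subset\mathcal P$ and closure under tensor products. The other two closure properties hold because $St$ is self-dual and extensions of tilting modules split. The map $k\to A$ splits after tensoring with $St$, so $C\in\mathcal A$.

(b) The bounded homotopy category of tilting modules is monoidally equivalent to the bounded derived category of $G$-modules. So $F$ induces a triangulated monoidal functor from the latter to $D^b(\mathcal V)$. For $X\in\mathcal A$ the object $FX\otimes FSt$ is concentrated in degree zero. Tensoring with $FSt$ is exact and faithful, hence $FX$ is concentrated in degree zero too.

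(c) We have $L(r)\in\mathcal A$ by Andersen's theorem, [A], and $T(s)^{(n)}\in\mathcal A$ by (1). Let $L=L(r)\otimes L(s)^{(n)}$ and $P=Q_{r'}\otimes L(s')^{(n)}$, with $s,s'$ in the alcove. Then $\dim\operatorname{Hom}(FL,FP)$ is the number of trivial summands of $\operatorname{Hom}_{G_n}(L,P)$.

This module vanishes unless $r=(q-1)\rho+w_0r'$. In that case it is $(L(s)^*\otimes L(s'))^{(n)}$, which has one trivial summand if $s=s'$ and none otherwise. So $FL$ has length one, and each simple object occurs exactly once. $\square$

Every $X\in\mathcal A$ therefore fits into a functorial short exact sequence in $\mathcal A$,
$$0\to X\to A\otimes X\to C\otimes X\to0,\qquad A\otimes X\in\mathcal P.\tag{2}$$

## 2. Cohomology of the unipotent radical and Bott reciprocity

In Sections 2, 3 and 4 we take $G=SL_2$ and identify weights with integers. The indecomposable objects of $\mathcal P$ are the $T(l)$ with $l\geq q-1$, and those of $\mathcal N$ have $l\geq pq-1$. The simple objects of $\mathcal V$ are $L_a=FL(a)$ for $0\leq a<(p-1)q$.

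**Lemma 3.** *A $G$-module with all weights less than $pq$ lies in $\mathcal A$. Every object of $\mathcal V$ is the image of such a module.*

**Proof.** Simple modules with this property lie in $\mathcal A$ by Lemma 2(c), and $\mathcal A$ is closed under extensions. By (V), any object of $\mathcal V$ is the cokernel of $F(g)$, for a map $g$ between tilting modules with weights less than $pq$. The kernel, image and cokernel of $g$ lie in $\mathcal A$, so this object is $F(\operatorname{Coker}g)$. $\square$

The group algebra of $U_{n+1}$ is $k[e_0,\dots,e_n]/(e_0^p,\dots,e_n^p)$, where the divided power $e_j$ lowers weights by $2p^j$. For odd $p$,
$$H^*(U_{n+1},k)=\Lambda(\lambda_0,\dots,\lambda_n)\otimes k[y_0,\dots,y_n],\tag{3}$$
see [J, I.4]. Here $\lambda_j$ has degree $1$ and weight $2p^j$, and $y_j$ has degree $2$ and weight $2p^{j+1}$. For $p=2$ the ring is $k[\lambda_0,\dots,\lambda_n]$, and we put $y_j=\lambda_j^2$. The class $y=y_n$ has weight $2pq$ and is inflated from $U_{n+1}/U_n$.

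For a $U_{n+1}\mathbb T$-module $M$, set
$$\widehat H(M)=H^*(U_{n+1},M)[y^{-1}].$$
This space is graded by degree and by weight. Let $\mathbf H^i(M)$, $i\in\mathbb Z$, be its component of degree $i$ and weight zero. Both $\widehat H$ and $\mathbf H^*$ have long exact sequences and cup products.

**Lemma 4.** *If $P\in\mathcal N$, then $\widehat H(P)=0$. If $P=T(l)$ with $q-1\leq l\leq pq-2$, then $H^*(U_{n+1},P)$ is free over $k[y]$. It has a basis consisting of classes of degree $0$ with weights in $[2-pq,0]$ and classes of degree $1$ with weights in $[2,pq]$.*

**Proof.** Write $P=Q_r\otimes T(s)^{(n)}$. Since $Q_r$ is free over $U_n$,
$$H^*(U_{n+1},P)=H^*\big(U_{n+1}/U_n,\;Q_r^{U_n}\otimes T(s)^{(n)}\big),\qquad Q_r^{U_n}=(e_0\cdots e_{n-1})^{p-1}Q_r.$$
The weights of $Q_r$ lie in $[2-2q,2q-2]$, and $(e_0\cdots e_{n-1})^{p-1}$ lowers weights by $2q-2$. So the weights of $Q_r^{U_n}$ lie in $[2-2q,0]$. As $e_n$ lowers weights by $2q$, it acts on this space by zero. Therefore
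$$H^*(U_{n+1},P)=Q_r^{U_n}\otimes H^*(U_1,T(s))^{(n)}.$$

If $s\geq p-1$, then $T(s)$ is free over $U_1$ and $y$ acts by zero. If $s\leq p-2$, then $T(s)$ is a single Jordan block of size $s+1<p$. The periodic resolution of $k$ shows that the second factor is then free over $k[y]$ on two classes. One has degree $0$ and weight $-qs$, the other degree $1$ and weight $q(s+2)$. Adding weights gives the statement. $\square$

For $0\leq m\leq pq-2$, the line bundle $\mathcal O(m)$ on $G/B$ has only the cohomology $H^0=\nabla(m)$, which lies in $\mathcal A$. Its Euler characteristic in the Grothendieck group of $\mathcal V$ is $\mathcal E(m)=[F\nabla(m)]$. The next statement is our analogue of Proposition 1 of [GS]. Recall that tilting $SL_2$-modules are self-dual.

**Proposition 1.** *Let $P=T(l)$ with $q-1\leq l\leq pq-2$, and let $L$ be the simple quotient of $FP$. Let $0\leq m\leq pq-2$. Then $\mathbf H^i(P\otimes k_m)=0$ for $i\neq0$, and the natural map*
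$$(P\otimes\nabla(m))^G\to\mathbf H^0(P\otimes k_m)\tag{4}$$
*is an isomorphism. Moreover,*
$$[F\nabla(m):L]=\dim\mathbf H^0(P\otimes k_m).$$

**Proof.** After tensoring with $k_m$, the basis of Lemma 4 has weights in $[2-pq,pq-2]$ in degree $0$, and in $[2,2pq-2]$ in degree $1$. A basis vector contributes to $\mathbf H^*$ only if its weight is divisible by $2pq$. Hence $\mathbf H^*(P\otimes k_m)$ is the space of $U_{n+1}\mathbb T$-invariants, placed in degree $0$.

The divided powers $e_j$ with $j>n$ lower weights by at least $2pq$, so they vanish on $P$. Our space is therefore $(P\otimes k_m)^B$, and (4) is Frobenius reciprocity.

The module $P'=P\otimes\nabla(m)$ lies in $\mathcal P$, and $[F\nabla(m):L]=\dim\operatorname{Hom}(\mathbf 1,FP')$. Decompose $P'$ into indecomposables. By Lemma 1 this Hom space is the quotient of $(P')^G$ by the invariants of the summands which lie in $\mathcal N$. Those invariants vanish in $\mathbf H^0(P')$ by Lemma 4. Since (4) is injective and factors through $\mathbf H^0(P')$, they are zero. $\square$

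**Corollary 1.** *With the same notations,*
$$[FP]=\sum_{m=0}^{pq-2}[\mathcal E(m):L]\;\mathcal E(m).$$

**Proof.** The multiplicity of $\nabla(m)$ in a good filtration of the tilting module $P$ is $\dim\operatorname{Hom}_G(P,\nabla(m))$. Apply Proposition 1. $\square$

This BGG type reciprocity recovers the factorization of the Cartan matrix found in [BEO].

Define the *slope* of a class of degree $i$ and weight $\mu$ by
$$\sigma=i-\frac{\mu}{pq}.$$
The class $y$ has slope zero, and all generators of $H^*(U_{n+1},k)$ have non-negative slope. Any $U_{n+1}\mathbb T$-module $M$ has a finite filtration by characters. So the slopes in $\widehat H(M)$ form a discrete set which is bounded below. Let $v(M)$ be its minimum, or $+\infty$ if $\widehat H(M)=0$. Note that $v(M\otimes k_\mu)=v(M)-\mu/pq$.

**Lemma 5.** *For any $M$ one has $v(M\otimes St\otimes k_{q-1})\leq v(M)$.*

**Proof.** For $0\leq j<n$ put $S_j=L(p-1)^{(j)}\otimes k_{(p-1)p^j}$. By Steinberg's theorem the tensor product of the $S_j$ is $St\otimes k_{q-1}$. So it suffices to show that $v(M\otimes S_j)\leq v(M)$ for all $M$.

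The operator $e_j$ is a $U_{n+1}$-endomorphism of $S_j$ with a single Jordan block. It gives two exact sequences
$$0\to k\to S_j\to S_j/k\to0,\qquad 0\to S_j/k\to S_j\otimes k_{2p^j}\to k_{2p^{j+1}}\to0.$$
Tensor them with $M$. We may assume that $v=v(M)$ is finite. Take a non-zero class $z\in\widehat H(M)$ of slope $v$. If its image in $\widehat H(M\otimes S_j)$ is non-zero, we are done.

Otherwise $z=\partial z'$, where $z'\in\widehat H(M\otimes S_j/k)$ has slope $v-1$. If $z'$ has non-zero image in $\widehat H(M\otimes S_j\otimes k_{2p^j})$, then
$$v(M\otimes S_j)\leq v-1+\frac{2p^j}{pq}\leq v.$$

In the remaining case $z'=\partial z''$, where $z''\in\widehat H(M\otimes k_{2p^{j+1}})$ is non-zero of slope $v-2$. Since $j<n$, this gives $v\leq v-2+2p^{j+1}/pq<v$, a contradiction. $\square$

**Proposition 2.** *If $X\in\mathcal A$, then $\mathbf H^i(X)=0$ for $i<0$.*

**Proof.** By Lemma 4, $v(P)\geq0$ for every $P\in\mathcal P$. As $X\otimes St\in\mathcal P$, Lemma 5 gives
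$$v(X)\geq-\frac{q-1}{pq}>-1.$$
In weight zero the slope equals the degree. $\square$

## 3. Extension groups

The first statement of this section holds for any $G$. By a $\delta$-functor on $\mathcal A$ we mean a sequence of linear functors $\mathbf h^i$, $i\geq0$, with natural long exact sequences beginning with $0\to\mathbf h^0$. By a product on it we mean natural maps $\mathbf h^i(X)\otimes\mathbf h^j(Y)\to\mathbf h^{i+j}(X\otimes Y)$ which commute with connecting maps in each variable, with the usual signs. The main example is
$$\mathbf e^i(X)=\operatorname{Ext}^i_{\mathcal V}(\mathbf 1,FX)$$
with the cup product.

**Proposition 3.** *(a) A morphism from $\mathbf e$ to a $\delta$-functor is determined by its values on the images of $P^G\to\mathbf e^0(P)$ for $P\in\mathcal P$.*

*(b) Let $\mathbf h$ be a $\delta$-functor with a natural map $X^G\to\mathbf h^0(X)$. Assume that $P_0^G\to\mathbf h^*(P_0)$ is bijective, and that $\mathbf h^*(P)=0$ for all other indecomposable $P\in\mathcal P$. Then there is a unique isomorphism $\theta:\mathbf e\to\mathbf h$ compatible with the maps from $X^G$.*

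*(c) If moreover $\mathbf h$ has a product which extends the tensor product of invariants, then $\theta$ preserves products.*

**Proof.** For any $\delta$-functor, (2) identifies $\mathbf h^0(X)$ with the kernel of $\mathbf h^0(A\otimes X)\to\mathbf h^0(A\otimes C\otimes X)$. Hence a natural transformation in degree zero extends uniquely from $\mathcal P$ to $\mathcal A$.

If $\mathbf h^i$ vanishes on $\mathcal P$ for all $i>0$, then (2) gives exact sequences
$$\mathbf h^{i-1}(A\otimes X)\to\mathbf h^{i-1}(C\otimes X)\to\mathbf h^i(X)\to0,\qquad i>0.\tag{5}$$
Thus $\mathbf h$ is effaceable, and so universal. Grothendieck's argument applies here because $\mathcal A$ is closed under extensions. The functor $\mathbf e$ has this vanishing property, since $F\mathcal P$ consists of injective objects. Together with Lemma 1 this proves (a).

In (b) both functors are universal. By Lemma 1, for $P\in\mathcal P$ the spaces $\mathbf e^0(P)$ and $\mathbf h^0(P)$ are the same quotient of $P^G$. This gives $\theta$.

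In (c), products are preserved in degree zero for $X,Y\in\mathcal P$, where all classes come from invariants. The same follows for all $X,Y$, since $\mathbf h^0(X\otimes Y)$ embeds into $\mathbf h^0(A\otimes X\otimes A\otimes Y)$. Now use (5) and induction on each of the two degrees. $\square$

We return to $G=SL_2$. By Lemma 3, the next theorem covers all pairs of objects of $\mathcal V$.

**Theorem 1.** *For $X,Y\in\mathcal A$ there is a natural isomorphism*
$$\operatorname{Ext}^*_{\mathrm{Ver}_{p^{n+1}}}(FX,FY)\simeq\Big(\operatorname{Ext}^*_{U_{n+1}}(X,Y)[y^{-1}]\Big)^{\mathbb T}.$$
*It is compatible with connecting maps, tensor products and Yoneda products.*

**Proof.** By Proposition 2, $\mathbf H$ is a $\delta$-functor on $\mathcal A$. Lemma 4 and Proposition 1 with $m=0$ show that it satisfies the assumptions of Proposition 3(b). Hence $\mathbf e\simeq\mathbf H$, compatibly with cup products. Apply this to $Y\otimes X^*$. On both sides the Yoneda product is the cup product followed by an evaluation map. $\square$

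**Theorem 2.** *For every prime $p$ and every $n\geq1$ there is an isomorphism of graded algebras*
$$\operatorname{Ext}^*_{\mathrm{Ver}_{p^{n+1}}}(\mathbf 1,\mathbf 1)\simeq E_n(p).$$
*The inclusion $\mathrm{Ver}_{p^n}\subset\mathrm{Ver}_{p^{n+1}}$ induces the natural inclusion $E_{n-1}(p)\subset E_n(p)$.*

**Proof.** By Theorem 1 we have to compute $\mathbf H^*(k)$. Let $p$ be odd. A monomial of weight zero cannot contain $\lambda_0$, since all other generators in (3) have weights divisible by $p$. Put
$$x_i=y_{n-i},\qquad \xi_i=\lambda_{n+1-i},\qquad 1\leq i\leq n.$$
Their slopes are $2-2/p^i$ and $1-2/p^i$. A monomial $w$ in these elements has even weight $\mu$, so its slope is an integer if and only if $2pq$ divides $\mu$. The map $w\mapsto wy^{-\mu/2pq}$ is therefore an algebra isomorphism $E_n(p)\to\mathbf H^*(k)$. It turns slope into degree.

For $p=2$ put $x_i=\lambda_{n-i}$, which has slope $1-2^{-i}$, and use the map $w\mapsto w\lambda_n^{-\mu/2q}$.

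For the last assertion we may assume $n\geq2$. Mark by a prime all objects defined with $n-1$ in place of $n$. The inclusion $\iota:\mathcal V'\to\mathcal V$ is a tensor functor taking $L'_1$ to $L_p$, [BEO]. For $X\in\mathcal A'$ the module
$$X^{(1)}\otimes St=L(p-1)\otimes(X\otimes St')^{(1)}$$
is tilting by Donkin's formula, so $X^{(1)}\in\mathcal A$.

The functors $X\mapsto\iota F'X$ and $X\mapsto F(X^{(1)})$ both send $L(1)$ to $L_p$. Tilting modules form the additive Karoubi envelope of the Temperley–Lieb category, see [BEO]. So a monoidal functor on them is determined by the image of $L(1)$ with its non-degenerate pairing. On a simple object this pairing is unique up to a scalar, which is absorbed by rescaling the object. Hence the two functors are monoidally isomorphic on tilting modules. By (2) and exactness the isomorphism extends to $\mathcal A'$.

The Frobenius map $\mathrm{Fr}:U_{n+1}\to U_n$ pulls $\lambda_j,y_j$ back to $\lambda_{j+1},y_{j+1}$, and in particular $y'$ to $y$. We obtain two morphisms of $\delta$-functors on $\mathcal A'$,
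$$\theta\circ\iota,\ \ \mathrm{Fr}^*\circ\theta'\ :\ \mathbf e'(X)\to\mathbf H(X^{(1)}).$$
They agree on invariants, hence coincide by Proposition 3(a). Finally, $\mathrm{Fr}^*$ sends $x_i$ to $x_i$ and $\xi_i$ to $\xi_i$. $\square$

**Example.** For $\mathrm{Ver}_8$ the weight zero part of $k[\lambda_0,\lambda_1,\lambda_2^{\pm1}]$ is generated by
$$u_1=\lambda_1^2\lambda_2^{-1},\qquad u_2=\lambda_0^2\lambda_1\lambda_2^{-1},\qquad u_3=\lambda_0^4\lambda_2^{-1}.$$
The cohomology ring is $k[u_1,u_2,u_3]/(u_1u_3-u_2^2)$, with $u_i$ in degree $i$.

We now turn to arbitrary simple objects. For $0\leq a,b\leq p-1$ put
$$I(a,b)=\{|a-b|,|a-b|+2,\dots,a+b\},\qquad J(a,b)=\{c\in I(a,b)\mid c\leq2p-4-a-b\},$$
and define
$$\varphi_{a,b}(t,z)=\sum_{c\in I(a,b)}z^{-c}+\sum_{c\in J(a,b)}\frac{tz^{c+2}+t^2z^{2p-c}}{1-t^2z^{2p}},\qquad \psi_{a,b}(t,z)=\sum_{c\in J(a,b)}\big(z^{-c}+tz^{c+2}\big).$$

**Theorem 3.** *Let $0\leq a,b<(p-1)q$ have $p$-adic digits $a_0,\dots,a_n$ and $b_0,\dots,b_n$. Expand*
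$$\psi_{a_n,b_n}(t,z^q)\prod_{j=0}^{n-1}\varphi_{a_j,b_j}(t,z^{p^j})=\sum_{i,\mu}N_{i,\mu}\,t^iz^\mu$$
*as a power series in $t$. Then*
$$\dim\operatorname{Ext}^d_{\mathrm{Ver}_{p^{n+1}}}(L_a,L_b)=\sum_{m\in\mathbb Z}N_{d+2m,\;2pqm}.$$

**Proof.** The module $L(a)$ is generated over $U_{n+1}$ by its highest vector. This vector is killed by $e_j^{a_j+1}$: either $a_j=p-1$, or the resulting weight does not occur in $L(a)$. Comparing dimensions, we see that $L(a)$ is the outer tensor product of the modules $k[e_j]/(e_j^{a_j+1})$. The Künneth formula gives
$$\operatorname{Ext}^*_{U_{n+1}}(L(a),L(b))=\bigotimes_{j=0}^n\operatorname{Ext}^*_{U_1}(L(a_j),L(b_j))^{(j)},$$
and $y$ acts on the last factor.

The homomorphisms between the Jordan blocks $L(a_j)$ and $L(b_j)$ have weights $-c$ for $c\in I(a_j,b_j)$. The module $L(a_j)\otimes L(b_j)$ is the sum of a $U_1$-free module and of the $L(c)$ with $c\in J(a_j,b_j)$. The cohomology of $L(c)$ was described in the proof of Lemma 4. So the $j$-th factor has series $\varphi_{a_j,b_j}(t,z^{p^j})$.

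After inverting $y$, the last factor becomes free over $k[y^{\pm1}]$, with a basis counted by $\psi_{a_n,b_n}(t,z^q)$. Take the weight zero part and apply Theorem 1. $\square$

**Example.** In $\mathrm{Ver}_9$ the Poincaré series of $\operatorname{Ext}^*(L_0,L_4)$ is $(t+t^2)/(1-t^4)$.

## 4. Support varieties and thick ideals

Let $\Gamma$ be a finite group scheme. For a module or a bounded complex $X$, let $V(X)$ be its cohomological support variety. One has $V(X\otimes Y)=V(X)\cap V(Y)$. If $V(X)\subset V(Y)$, then $X$ lies in the thick tensor ideal of the derived category generated by $Y$ and the projective modules. For these facts see [SFB], [FP] and [BIKP]. The following consequence is a standard nilpotence argument, compare [Ba].

**Lemma 6.** *Let $y\in H^*(\Gamma,k)$ have positive even degree and let $Y\neq0$ be a module. Put $C_Y=(Y\otimes Y^*)/k$, and let $\eta:C_Y[-1]\to k$ be the connecting morphism. If $V(X)\subset V(Y)\cup\{y=0\}$, then $y^N\eta^{\otimes N}\otimes\operatorname{id}_X=0$ for some $N$.*

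**Proof.** The complexes $X$ on which $y\otimes\eta$ is tensor nilpotent form a thick tensor ideal, [Ba]. This ideal contains $Y$, because $\eta\otimes\operatorname{id}_Y=0$. Hence it contains the projective modules. It also contains the cone of $y$, which is killed by $y^2$ and has support $\{y=0\}$. So it contains $X$. $\square$

Let $E=E_n(p)$. For $M\in\mathcal V$, let $\operatorname{supp}M\subset\operatorname{Proj}E$ be the zero set of the kernel of $E\to\operatorname{Ext}^*(M,M)$. The reduced ring of $E$ is a Veronese subring of $k[x_1,\dots,x_n]$. So, as a topological space, $\operatorname{Proj}E$ is the weighted projective space with weights $q-q/p^i$, $1\leq i\leq n$.

**Theorem 4.** *For all objects $M,M'$ of $\mathrm{Ver}_{p^{n+1}}$ one has*
$$\operatorname{supp}(M\otimes M')=\operatorname{supp}M\cap\operatorname{supp}M'.$$
*Taking supports gives a bijection between the thick tensor ideals of the stable category of $\mathrm{Ver}_{p^{n+1}}$ and the specialization closed subsets of $\operatorname{Proj}E$.*

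**Proof.** Take $\Gamma=U_{n+1}$, and let $\Omega\subset V(k)$ be the open set $y\neq0$. The torus acts on $\Omega$ with finite stabilizers. So the fibres of the quotient map $\pi:\Omega\to\operatorname{Spec}E_{\mathrm{red}}$ are orbits.

Write $M=FX$ and $M'=FY$. By Theorem 1, the kernel of $E\to\operatorname{Ext}^*(M,M)$ is the invariant part of the ideal defining $V(X)\cap\Omega$. Hence its zero set is $\pi(V(X)\cap\Omega)$. Since $V(X)$ and $V(Y)$ are $\mathbb T$-stable, the tensor product formula follows from the one for $\Gamma$.

By Theorem 1 all extension groups are finitely generated over $E$, so every closed subset of $\operatorname{Proj}E$ is a support, [BPW]. It remains to show that $\operatorname{supp}M\subset\operatorname{supp}M'$ forces $M$ into the thick tensor ideal generated by $M'$.

Replace $Y$ by $Y\oplus St$, which does not change $M'$ in the stable category. Then $V(X)\subset V(Y)\cup\{y=0\}$. Also $C_Y\in\mathcal A$, because $k\to Y\otimes Y^*$ now splits after tensoring with $St$. By Lemma 6 and Theorem 1,
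$$(F\eta)^{\otimes N}\otimes\operatorname{id}_M=0$$
for some $N$. Thus $M$ is a summand of the tensor product of $M$ with the cone of $(F\eta)^{\otimes N}$. This cone is an iterated extension of shifts of the objects $F(Y\otimes Y^*\otimes C_Y^{\otimes j})$, $j<N$, which lie in the required ideal. $\square$

## 5. Groups of higher rank

In this section $\ell\geq2$. Then $p\geq2h-2$ implies that $p$ is odd and $p>h$. Let $\mathfrak g$ and $\mathfrak u$ be the Lie algebras of $G$ and $U$.

We work with the infinitesimal group $\Gamma=G_nB_{n+1}$, which is normalized by $\mathbb T$. The Frobenius map identifies $\Gamma/G_n$ with $B_1$. One has $H^*(B_1,k)=S(\mathfrak u^*)^{(1)}$, with generators in degree $2$, [J, II.12]. By inflation we get a class $y_\beta\in H^2(\Gamma,k)$ of weight $pq\beta$ for each positive root $\beta$. Put
$$y=\prod_{\alpha\text{ simple}}y_\alpha,\qquad K_\beta=\operatorname{Cone}\big(y_\beta:k_{pq\beta}[-2]\to k\big),\qquad K=\bigotimes_{\beta\text{ not simple}}K_\beta.$$
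The cones are taken as bounded complexes of $\Gamma\mathbb T/G_n$-modules. Let $u:k\to K$ be the natural map. For a bounded complex $M$ of $\Gamma\mathbb T$-modules we now set
$$\widehat H(M)=H^*(\Gamma,M\otimes K)[y^{-1}],\qquad\mathbf H^*(M)=\widehat H(M)^{\mathbb T}.$$
For a $G$-module $X$, the map $u$ induces $X^G\to\mathbf H^0(X)$.

**Lemma 7.** *One has $\widehat H(P)=0$ for $P\in\mathcal N$. The map $P_0^G\to\mathbf H^*(P_0)$ is bijective, and $\mathbf H^*(P)=0$ for all other indecomposable $P\in\mathcal P$.*

**Proof.** Let $P$ be as in (1). It is injective over $G_n$, so $H^*(\Gamma,P\otimes K)$ vanishes unless $r=(q-1)\rho$. In that case it is the $n$-th twist of $H^*(B_1,T(s)\otimes K)$.

If $\lambda$ is $p$-singular, the support variety of $\nabla(\lambda)$ contains no regular nilpotent element, [NPV]. By linkage the same holds for $T(\lambda)$. It then holds for every $T(s)$ with $s$ outside the alcove, since translation from a wall makes $T(s)$ a summand of some $T(\lambda)\otimes Y$ with $\lambda$ singular. The set $y\neq0$ in $\mathfrak u$ consists of regular elements. So $y$ acts nilpotently on $H^*(B_1,T(s)\otimes K)$, which proves the first claim.

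Let $s$ be in the alcove, and suppose that $\mathbf H^*(P)\neq0$. Then $H^*(B_1,L(s))$ has a weight $p\nu$ with $\nu$ in the root lattice. This weight space equals $\operatorname{Ext}^*_{G_1\mathbb T}(D,L(s))$, where $D$ is the baby Verma module generated by a lowest vector of weight $p\nu$. The highest weight $p\nu+2(p-1)\rho$ of $D$ lies in the dot orbit of $0$ under the affine Weyl group. The linkage principle for $G_1\mathbb T$, [J, II.9], forces $s=0$.

For $s=0$, the space $H^*(B_1,K)$ is the polynomial ring in the $y_\alpha$ with $\alpha$ simple. After inverting $y$, its weight zero part is $k$. $\square$

Let $R=H^{\mathrm{ev}}(\Gamma,k)$. By [FS], it is a finitely generated algebra, and $\widehat H(M)$ is a finitely generated $R[y^{-1}]$-module.

By [SFB], $V(k)$ is naturally homeomorphic to the variety of homomorphisms $\mathbb G_{a(n+1)}\to\Gamma$. A class of degree $i$ gives a function on this variety of degree $pqi/2$ with respect to dilations of $\mathbb G_a$. By [So], the homomorphisms $\mathbb G_{a(n+1)}\to G$ are
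$$t\mapsto\prod_{j=0}^n\exp(t^{p^j}a_j),$$
where $a_0,\dots,a_n$ are commuting nilpotent elements of $\mathfrak g$. Such a homomorphism lands in $\Gamma$ if and only if $a_0\in\mathfrak u$. By naturality, $y_\beta$ vanishes on it if and only if $a_0$ has zero component in $\mathfrak g_{-\beta}$.

Let $e\in\mathfrak u$ be a sum of non-zero root vectors for the negative simple roots. Its centralizer $\mathfrak g^e$ is an abelian subalgebra of $\mathfrak u$ of dimension $\ell$. Therefore
$$Z:=V(K)\cap\{y\neq0\}=\mathbb T\cdot S,\qquad S=\{e\}\times(\mathfrak g^e)^n.\tag{6}$$
Any element of $R$ which vanishes on $Z$ acts nilpotently on $\widehat H(M)$.

**Proposition 4.** *If $X\in\mathcal A$, then $\mathbf H^i(X)=0$ for $i<0$.*

**Proof.** Define the slope of a class of degree $i$ and weight $\mu$ by $\sigma=i-\langle\mu,2\rho^\vee\rangle/pq$. The class $y$ has slope zero. Let $c\in k^\times$ act by
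$$a_j\mapsto c^{p^j}\operatorname{Ad}(\rho^\vee(c))\,a_j.$$
All roots have height less than $p$, so this action preserves $S$ and contracts it to the point $o=(e,0,\dots,0)$. A class of slope $\sigma$ gives a function of degree $pq\sigma/2$ for this action. Hence classes in $R$ of negative slope vanish on $Z$, and classes of slope zero are constant on $S$.

Choose finitely many generators of $R$, homogeneous for degree and weight. Those of negative slope act nilpotently on $\widehat H(M)$. So the minimal slope $v(M)$ is defined, as in Section 2.

Let $\zeta_1,\dots,\zeta_m$ be the generators of positive slope, and let $K'$ be the tensor product of their cones, defined in the same way as $K_\beta$. A class of minimal slope is not in the image of $\zeta_j$, so it survives in the cone. Applying this $m$ times we get
$$v(X\otimes K')\leq v(X).\tag{7}$$

Since $R$ separates points, the only common zero of the $\zeta_j$ on $S$ is $o$. On the other hand, $V(St)$ meets $Z$, because $\widehat H(A)\neq0$ by Lemma 7. Being closed and stable under $\mathbb T$ and dilations, it contains $\mathbb T\cdot o$. Thus
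$$V(K\otimes K')\subset V(St)\cup\{y=0\}.$$

Apply Lemma 6 to $K\otimes K'$ and $\eta:C[-1]\to k$. We get an integer $N$, independent of $X$, such that
$$\widehat H(X\otimes K')\to\widehat H\big(\operatorname{Cone}(\eta^{\otimes N})\otimes X\otimes K'\big)$$
is injective. The cone is an iterated extension of the $A\otimes C^{\otimes j}[-j]$ for $j<N$, and $K'$ is an iterated extension of finitely many shifted characters.

The modules $A\otimes C^{\otimes j}\otimes X$ lie in $\mathcal P$. By Lemma 7 only finitely many indecomposable objects of $\mathcal P$ have $\widehat H\neq0$, so $v$ is bounded below on $\mathcal P$. Together with (7), this shows that $v$ is bounded below on the whole of $\mathcal A$.

Suppose that $\mathbf H^i(X)\neq0$ with $i<0$. Since $\mathbf H^i(A\otimes X)=0$, the sequence (2) gives $\mathbf H^{i-1}(C\otimes X)\neq0$. Repeating this, we obtain $v(C^{\otimes j}\otimes X)\leq i-j$ for all $j$, a contradiction. $\square$

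**Theorem 5.** *Let $G$ be simple and simply connected of rank $\ell$, let $p\geq2h-2$, and let $\mathcal V=\mathrm{Ver}_{p^{n+1}}(G)$. Then $\operatorname{Ext}^*_{\mathcal V}(\mathbf 1,\mathbf 1)$ is a finitely generated algebra of Krull dimension $n\ell$. For all $M,M'\in\mathcal V$, the module $\operatorname{Ext}^*_{\mathcal V}(M,M')$ is finitely generated over it.*

**Proof.** For $\ell=1$ this follows from Theorems 1 and 2, so let $\ell\geq2$.

We first construct a product on $\mathbf H$. The cone of $k\to K_\beta$ is a character placed in odd degree. Since $p$ is odd, its symmetric square is zero. Hence the map $K_\beta=k\otimes K_\beta\to S^2K_\beta$ is a quasi-isomorphism. Composing the projection $K_\beta\otimes K_\beta\to S^2K_\beta$ with its inverse, and tensoring over $\beta$, we obtain
$$\tau:K\otimes K\to K,\qquad\tau\circ(u\otimes\operatorname{id})=\operatorname{id}.$$

The cup product followed by $\tau$ is a product on $\mathbf H$ which extends the tensor product of invariants. It is bilinear over $R_0=R[y^{-1}]^{\mathbb T}$. By Lemma 7 and Propositions 3 and 4,
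$$\operatorname{Ext}^*_{\mathcal V}(\mathbf 1,FX)\simeq\mathbf H^*(X),\qquad X\in\mathcal A,$$
compatibly with products. By bilinearity, $f\mapsto fu$ is an algebra homomorphism $\phi:R_0\to\operatorname{Ext}^*_{\mathcal V}(\mathbf 1,\mathbf 1)$, and $R_0$ acts on $\mathbf H^*(X)$ through $\phi$.

Since $\mathbb T$ is linearly reductive, $R_0$ is a finitely generated algebra and $\mathbf H^*(X)$ is a finitely generated $R_0$-module. By Lemma 2(c) this applies to all simple objects of $\mathcal V$. Induction on the length of $M'\otimes M^*$ now gives both finiteness statements.

An element of $R_0$ which vanishes on $Z$ has nilpotent image under $\phi$. Conversely, let $\phi(f)=0$. After multiplying $f$ by a power of $y$ we have
$$f\otimes\operatorname{id}_K=\tau\circ(fu\otimes\operatorname{id}_K)=0,$$
so $f$ vanishes on $Z$. The Krull dimension is therefore $\dim Z/\mathbb T$, which equals $n\ell$ by (6). $\square$

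## References

[A] H. H. Andersen, $p$-filtrations and the Steinberg module. J. Algebra 244 (2001).

[Ba] P. Balmer, Spectra, spectra, spectra: tensor triangular spectra versus Zariski spectra of endomorphism rings. Algebr. Geom. Topol. 10 (2010).

[BE1] D. Benson, P. Etingof, Symmetric tensor categories in characteristic 2. Adv. Math. 351 (2019).

[BE2] D. Benson, P. Etingof, On cohomology in symmetric tensor categories in prime characteristic. Homology Homotopy Appl. 24 (2022).

[BEO] D. Benson, P. Etingof, V. Ostrik, New incompressible symmetric tensor categories in positive characteristic. Duke Math. J. 172 (2023).

[BIKP] D. Benson, S. Iyengar, H. Krause, J. Pevtsova, Stratification for module categories of finite group schemes. J. Amer. Math. Soc. 31 (2018).

[BPW] P. A. Bergh, J. Plavnik, S. Witherspoon, Support varieties for finite tensor categories: complexity, realization, and connectedness. J. Pure Appl. Algebra 225 (2021).

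[Bo] R. Bott, Homogeneous vector bundles. Ann. of Math. 66 (1957).

[C] K. Coulembier, Monoidal abelian envelopes. Compos. Math. 157 (2021).

[EO] P. Etingof, V. Ostrik, Finite tensor categories. Mosc. Math. J. 4 (2004).

[FP] E. Friedlander, J. Pevtsova, $\Pi$-supports for modules for finite group schemes. Duke Math. J. 139 (2007).

[FS] E. Friedlander, A. Suslin, Cohomology of finite group schemes over a field. Invent. Math. 127 (1997).

[GS] C. Gruson, V. Serganova, Bernstein–Gel'fand–Gel'fand reciprocity and indecomposable projective modules for classical algebraic supergroups. Mosc. Math. J. 13 (2013).

[J] J. C. Jantzen, Representations of algebraic groups. Second edition, American Mathematical Society, 2003.

[NPV] D. Nakano, B. Parshall, D. Vella, Support varieties for algebraic groups. J. Reine Angew. Math. 547 (2002).

[N] J. Newton, Higher Verlinde categories of reductive groups. Preprint.

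[So] P. Sobaje, On exponentiation and infinitesimal one-parameter subgroups of reductive groups. J. Algebra 385 (2013).

[SFB] A. Suslin, E. Friedlander, C. Bendel, Infinitesimal 1-parameter subgroups and cohomology; Support varieties for infinitesimal group schemes. J. Amer. Math. Soc. 10 (1997).
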